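\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\CRT}{\mathcal{T}_{\mathsf e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\convd}{\xrightarrow{\,d\,}}
\newcommand{\bn}{\mathbf{n}}

\title{Lattice trees under the square condition\\ converge to the continuum random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every Cayley graph satisfying the square condition, the uniform lattice tree with $n$ edges, with its intrinsic metric rescaled by $n^{-1/2}$, converges in the Gromov--Hausdorff--Prokhorov sense to the Brownian continuum random tree. This covers the nearest-neighbour lattice $\Z^d$ for $d\ge16$, sufficiently spread-out lattices for all $d>8$, and a Cayley graph of every finitely generated non-amenable group. From the same condition we deduce a sub-Gaussian tail bound for the diameter, Benjamini--Schramm convergence, and an asymptotic formula for the number of lattice trees. The deduction uses no lace expansion and no small parameter.
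\end{abstract}

\section{Introduction and main results}

Many families of combinatorial trees share one scaling limit, the Brownian continuum random tree (CRT) of Aldous \cite{A2,A3}. For trees without labels this was established in the rooted case by Marckert and Miermont \cite{MM} and Haas and Miermont \cite{HM}, and in the unrooted case by Stufler \cite{St}. These proofs rest on exact recursive decompositions. Another classical family of unlabelled unrooted trees has no such decomposition. It consists of the \emph{lattice trees}, the finite subtrees of $\Z^d$ counted up to translation, which are the standard model of a branched polymer. Their branches must avoid each other, and hence interact on all scales.

Aldous \cite{Amass} predicted that a large lattice tree in high dimensions resembles the CRT, embedded in $\R^d$ by Brownian motions. Derbez and Slade \cite{DS} confirmed this for the distribution of mass in space, and they described the lengths of the paths joining two or three marked vertices. For spread-out trees conditioned on long survival instead of size, finer results are due to Holmes \cite{Ho}, Holmes and Perkins \cite{HP}, and Cabezas, Fribergh, Holmes and Perkins \cite{CFHP1,CFHP2}. All of these works rely on the lace expansion. To our knowledge, convergence of the uniform lattice tree of a given size \emph{as a metric space} has not been shown in any dimension $d\ge2$. We prove it under the standard criterion for mean-field behaviour, on arbitrary Cayley graphs.

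Let $\Lambda$ be an infinite group with identity $o$, and let $S\not\ni o$ be a finite symmetric generating set. The Cayley graph has the edges $\{x,xs\}$ for $x \in \Lambda$ and $s\in S$. Let $g_n$ be the number of its subtrees that have $n$ edges and contain $o$, and let $\mT_n$ be a uniform choice among them. For $\Lambda=\Z^d$, the translation class of $\mT_n$ is a uniform lattice tree. Write $\|T\|$ for the number of edges of $T$, and set
\[
\lambda=\limsup_{n} g_n^{1/n}\in[1,\infty),\qquad G(x,y)=\sum_{T\ni x,y}\lambda^{-\|T\|},
\]
where the sum ranges over finite subtrees. The \emph{square condition} \cite{TH,HS90} requires that
\begin{equation}\label{eq:square}
\sum_{u,v,w\in\Lambda}G(o,u)G(u,v)G(v,w)G(w,o)<\infty .
\end{equation}
We equip $\mT_n$ with its own graph distance $d_{\mT_n}$ and the uniform probability measure $\mu_n$ on its vertices.

\begin{theorem}\label{te:main}
Suppose that \eqref{eq:square} holds. Then there is a constant $c_S>0$ such that
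\[
(\mT_n,\ c_S\, n^{-1/2}d_{\mT_n},\ \mu_n)\convd(\CRT,d_{\CRT},\mu_{\mathsf e})
\]
in the Gromov--Hausdorff--Prokhorov sense. Furthermore, for some $C,c>0$ and all $n\ge1$ and $x\ge0$, the diameter obeys
\[
\mathbb P(\mathrm D(\mT_n)\ge x)\le C\exp(-cx^2/n).
\]
\end{theorem}

The second result describes the local shape. Let $[T]_R$ be the ball of radius $R$ around $o$ in the metric of $T$, regarded as a subgraph of the Cayley graph.

\begin{theorem}\label{te:loc}
Suppose that \eqref{eq:square} holds. Then there is a random infinite subtree $\mT_\infty\ni o$ with one end such that, for every $R$ and every finite tree $B$,
\[
\frac{1}{n+1}\,\#\{v\in\mT_n : [v^{-1}\mT_n]_R=B\}\to\mathbb P([\mT_\infty]_R=B)
\]
in probability. In particular, $\mT_n$ converges to $\mT_\infty$ in the Benjamini--Schramm sense.
\end{theorem}

The infinite tree determines the constants in the other results. Take three independent copies of it. Let $\kappa_3$ be the probability that any two of them meet only in $o$, and that $o$ is a leaf of the second and of the third. Let $\kappa_2=\lambda^{-1}\sum_{s\in S}\mathbb P(\mT_\infty\cap s\mT_\infty'=\emptyset)$, with $\mT'_\infty$ an independent copy.

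\begin{theorem}\label{te:count}
Suppose that \eqref{eq:square} holds. Then $\kappa_2,\kappa_3>0$ and
\[
g_n\sim(2\pi\kappa_3)^{-1/2}\,n^{-3/2}\lambda^n .
\]
\end{theorem}

The scaling constant will turn out to be $c_S=\sqrt{\kappa_3}/(2\kappa_2)$. On the $3$-regular tree, for example, $\kappa_3=1/288$ and $\kappa_2=1/12$. This gives the known values $g_n\sim12\pi^{-1/2}n^{-3/2}4^n$ and $c_S=2^{-3/2}$.

\begin{proposition}\label{pro:ex}
The square condition holds in each of the following cases.
\begin{enumerate}
\item[i)] $\Lambda=\Z^d$ with nearest-neighbour edges and $d\ge16$.
\item[ii)] $\Lambda=\Z^d$ with $d>8$ and $S=\{x:0<\|x\|_\infty\le L\}$ for $L$ sufficiently large.
\item[iii)] Simple random walk on the Cayley graph has spectral radius at most $10^{-3}$.
\end{enumerate}
\end{proposition}

Case i) follows from the infrared bound of Fitzner and van der Hofstad \cite{FH}, and case ii) is due to Hara and Slade \cite{HS90}. We verify case iii) in Section~\ref{sec:ex}. By a theorem of Thom \cite{Th}, every finitely generated non-amenable group has a Cayley graph as in iii). The square condition is expected to hold for the nearest-neighbour lattice also when $9\le d\le15$. In these dimensions our results remain conditional.

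Hara and Slade \cite{HS92} obtained the asymptotics $g_n\sim An^{-3/2}\lambda^n$ by the lace expansion, in case ii) and for the nearest-neighbour lattice in unspecified large dimensions. The square condition by itself was known to give the order of magnitude of the generating function of $(ng_n)_n$ near its singularity \cite{TH,HS90}; see \cite{MW} for hyperbolic lattices. Theorems~\ref{te:main}--\ref{te:count} show that it also determines the individual coefficients, the local limit and the scaling limit.

Our starting point is to split a tree at the median of three marked vertices. The three parts are independent, except that they have to avoid each other. The square condition makes this a local constraint. The main step is to prove that the local limit is unique and ergodic, so that the constraint costs a constant factor whatever the global shapes of the parts are. A Tauberian argument then gives the counting formula, and the self-similarity of the CRT identifies the limit.

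Several ingredients have earlier sources. Tree-graph inequalities go back to \cite{AN,BFG}. The self-similarity is due to Aldous \cite{Aself}, and Albenque and Goldschmidt \cite{AG} showed that it characterises the CRT. Our uniqueness proof is modelled on the bounded-interaction argument for one-dimensional Gibbs measures \cite{BLP}. Non-intersection probabilities of infinite clusters also serve as vertex factors in work on high-dimensional percolation \cite{BH}.

\subsection{Applications of the scaling limit}

The tail bound makes all powers of $n^{-1/2}\mathrm D(\mT_n)$ uniformly integrable. Hence
\[
\mathbb E[\mathrm D(\mT_n)^p]\sim c_S^{-p}\,n^{p/2}\,\mathbb E[\mathrm D(\CRT)^p]\qquad\text{for all } p>0.
\]
The moments on the right are listed in \cite{St}. For instance, $\mathbb E[\mathrm D(\mT_n)]\sim\frac43c_S^{-1}\sqrt{\pi n/2}$.

The proof can also keep track of positions. Let $x_1,x_2,\ldots$ be independent uniform vertices of $\mT_n$, and let $\xi_1,\xi_2,\ldots$ be independent points of $\CRT$ with law $\mu_{\mathsf e}$. Let $W$ be $\R^d$-valued Brownian motion indexed by $\CRT$.

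\begin{corollary}\label{co:space}
Let $\Lambda=\Z^d$ and suppose that \eqref{eq:square} holds. If for some $c'>0$ the convergence
\[
\big(c_Sn^{-1/2}d_{\mT_n}(x_i,x_j),\ c'n^{-1/4}(x_i-x_j)\big)_{i,j\le m}\convd\big(d_{\CRT}(\xi_i,\xi_j),\ W(\xi_i)-W(\xi_j)\big)_{i,j\le m}
\]
holds for $m=2$, then it holds for every $m$.
\end{corollary}

The case $m=2$ is provided by \cite{DS} for the lattices treated there.

\subsection*{Outline of the paper}
Section~\ref{sec:trees} introduces the weights and measures that we use. Sections~\ref{sec:crt} and~\ref{sec:loc} collect facts on scaling limits and local limits. Section~\ref{sec:proof} contains the proofs.

\subsection*{Notation}
We write $\mu(f)$ for the integral of $f$ with respect to $\mu$. The convolution of two sequences indexed by $\{0,1,\ldots\}$ is $a*b$, and $a^{*k}$ is the $k$-fold convolution. Positive constants $C,c$ may change from line to line. We set $\Delta=|S|$ and $z=1/\lambda\le1$. Except in Section~\ref{sec:ex}, condition \eqref{eq:square} is assumed throughout.

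\section{Lattice trees}\label{sec:trees}

Trees are subgraphs of the Cayley graph, and $\Lambda$ acts on them by left multiplication. A finite tree $T$ has $|T|=\|T\|+1$ vertices and \emph{weight} $w(T)=z^{\|T\|}$. A tree is \emph{rooted} if it contains $o$. For $v\in T$, the tree $v^{-1}T$ is $T$ re-rooted at $v$. A \emph{branch} is one of the two components left by deleting an edge. Any two branches are nested, are disjoint, or together contain all vertices.

A \emph{link} is a pair $(T,x)$ of a finite rooted tree and one of its vertices. Its translate by $u$ is called a link from $u$ to $ux$. The \emph{reversal} $(T,x)\mapsto(x^{-1}T,x^{-1})$ is a weight-preserving involution on links. The total weights of rooted trees and of links with $n$ edges are
\[
q_n=g_nz^n\qquad\text{and}\qquad a_n=(n+1)q_n .
\]
By \eqref{eq:square} we have $\sum_nq_n=G(o,o)<\infty$. The series $\chi(r)=\sum_na_nr^n$ has radius of convergence $1$.

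Let $P_n$ be the law of $\mT_n$. For $\bn=(n_1,\ldots,n_k)$ put
\[
P_\bn=P_{n_1}\otimes\dots\otimes P_{n_k},\qquad a_\bn=a_{n_1}\cdots a_{n_k},\qquad|\bn|=n_1+\dots+n_k .
\]
For $0<r<1$ let $Q_r$ give the link $(T,x)$ probability $w(T)r^{\|T\|}/\chi(r)$. We use the same symbol for the law of $T$, which is $\sum_na_nr^nP_n/\chi(r)$. A bounded sequence $\epsilon_n\ge0$ is \emph{negligible} if $\sum_na_n\epsilon_nr^n=o(\chi(r))$ as $r\uparrow1$.

\section{Scaling limits}\label{sec:crt}

The CRT $(\CRT,d_{\CRT},\mu_{\mathsf e})$ is the compact measured $\R$-tree coded by the Brownian excursion of duration one. The measure $\mu_{\mathsf e}$ has full support. We refer to \cite{Mi} for the Gromov--Hausdorff--Prokhorov (GHP) topology.

\begin{proposition}[Aldous \cite{A3,Aself}]\label{pro:crt}
\leavevmode
\begin{enumerate}
\item[i)] The variable $2d_{\CRT}(\xi_1,\xi_2)$ has density $te^{-t^2/2}$ on $[0,\infty)$. Its $p$th moment is $2^{p/2}\Gamma(1+p/2)$.
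\item[ii)] The median of $\xi_1,\xi_2,\xi_3$ splits $\CRT$ into three subtrees, whose masses have the Dirichlet$(\frac12,\frac12,\frac12)$ law. Mark the $i$th subtree at the median and at $\xi_i$, normalise its measure, and divide its distances by the square root of its mass. The resulting trees are independent of each other and of the masses, and each is distributed as $(\CRT,\xi_1,\xi_2)$.
\end{enumerate}
\end{proposition}

The next lemma is a form of Aldous's leaf-tightness criterion \cite{A3}.

\begin{lemma}\label{le:crit}
Let $\delta_{n,m}$ be the largest distance from a vertex of $\mT_n$ to the subtree spanned by $x_1,\ldots,x_m$. Suppose that for all $m$
\begin{equation}\label{eq:fdd}
\big(c_Sn^{-1/2}d_{\mT_n}(x_i,x_j)\big)_{i,j\le m}\convd\big(d_{\CRT}(\xi_i,\xi_j)\big)_{i,j\le m},
\end{equation}
and that for all $\eps>0$
\begin{equation}\label{eq:leaf}
\lim_{m\to\infty}\limsup_{n\to\infty}\mathbb P(\delta_{n,m}>\eps\sqrt n)=0 .
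\end{equation}
Then the GHP convergence in Theorem~\ref{te:main} holds.
\end{lemma}

\begin{proof}
The spanned subtree is a union of at most $m$ paths with tight rescaled lengths. So \eqref{eq:leaf} gives tightness in the Gromov--Hausdorff topology, and hence in the GHP topology. Any subsequential limit is a compact measured $\R$-tree. By \eqref{eq:fdd} and Gromov's reconstruction theorem, the support of its measure is a CRT. The support is thus connected, and contains the subtree spanned by any of its points. By \eqref{eq:leaf} it is the whole space.
\end{proof}

\section{Local weak limits}\label{sec:loc}

Let $\Omega$ be the set of all rooted trees, finite or infinite. A function or event on $\Omega$ is \emph{local} if it depends only on $[\omega]_R$ for some $R$. The local events generate a compact metrisable topology. A function $F$ on finite rooted trees is \emph{coarse} if it is bounded and $F(v^{-1}T)-F(T)\to0$ as $|T|\to\infty$, uniformly over $T$ and the neighbours $v$ of $o$ in $T$.

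\subsection{Mass transport}
The measures $\mu=P_n$ and $\mu=Q_r$ satisfy
\begin{equation}\label{eq:mtp}
\mu\big(\one_{v\in\omega}F(v^{-1}\omega)\big)=\mu\big(\one_{v^{-1}\in\omega}F(\omega)\big)\qquad\text{for } v\in\Lambda,\ F\ge0,
\end{equation}
since re-rooting at $v$ is a size-preserving bijection. This is the mass transport principle \cite{AL}. It passes to weak limits, because one may prescribe the path from $o$ to $v$, which is a local event, and afterwards sum over all paths.

A \emph{partition rule} assigns to $\omega$ a finite set $C(\omega)\ni o$ of its vertices such that $C(v^{-1}\omega)=v^{-1}C(\omega)$ for all $v\in C(\omega)$. For such a rule and bounded $F$, summing \eqref{eq:mtp} over $v$ gives
\begin{equation}\label{eq:avg}
\mu(F)=\mu\Big(|C(\omega)|^{-1}\sum_{v\in C(\omega)}F(v^{-1}\omega)\Big).
\end{equation}

\subsection{Grafting}
For a link $(U,u)$ and $s\in S$, the \emph{grafting map} $\phi=\phi_{U,u,s}$ is defined on the set of $\omega\in\Omega$ with $U\cap us\omega=\emptyset$. It joins $U$ to $us\omega$ by the edge $\{u,us\}$. The map $\phi$ is injective. If $B$ is local, then so is the image under $\phi$ of the part of $B$ in its domain.

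If $\omega$ has one end, then its finite branches containing $o$ form a sequence $U_0\subset U_1\subset\cdots$. They correspond bijectively to the grafting maps whose image contains $\omega$, with $U_j$ belonging to the map that has $d_U(o,u)=j$.

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Decomposition of pointed trees}

Consider a finite tree $T$ with three marked vertices $x_1,x_2,x_3$, translated so that their median is $o$. For $i=2,3$ let $T_i$ be the subtree spanned by $o$ and the component of $T-o$ containing $x_i$, with $T_i=\{o\}$ if $x_i=o$. Let $T_1$ consist of $o$ and the remaining edges. We call the three links $(T_i,x_i)$ the \emph{tripod decomposition}.

Let $I_3(T_1,T_2,T_3)$ be the indicator that any two of the trees meet only in $o$, and that $o$ has degree at most one in $T_2$ and in $T_3$. A triple of links is a tripod decomposition if and only if $I_3=1$ and, for $i=2,3$, we have $x_i\ne o$ unless $T_i=\{o\}$. Up to translation, the trees with $n$ edges and three marked vertices have total weight $(n+1)a_n$. Therefore
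\begin{equation}\label{eq:tripod}
0\le\sum_{|\bn|=n}a_\bn P_\bn(I_3)-(n+1)a_n\le2(q*a*a)_n,\qquad\text{and so}\qquad(n+1)a_n\le a^{*3}_n .
\end{equation}

It follows that $\chi(r)\to\infty$ as $r\uparrow1$. Indeed, the partial sums $\chi_N$ satisfy $r\chi_N'\le\chi_N^3$ for all $r>0$. If $\chi(1)$ were finite, they would stay uniformly bounded on some interval $[1,1+\eps]$, which is impossible. In particular, sequences tending to zero are negligible.

For cutting at an edge we use the function
\[
I_2(T_1,T_2)=z\sum_{s\in S}\one\{T_1\cap sT_2=\emptyset\}\le\Delta .
\]

We next bound the probability of distant intersections. Let $H(v)=\sum_uG(o,u)G(u,v)$, which is the total weight of pairs of consecutive links leading from $o$ to $v$. Let $H_R(v)$ be the contribution of the pairs with more than $R$ edges in total. Condition \eqref{eq:square} says that $H\in\ell^2(\Lambda)$. Hence
\begin{equation}\label{eq:open}
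\|H_R\|_2\to0\ \text{ as }R\to\infty,\qquad\qquad\sum_vH(v)H(y^{-1}v)\to0\ \text{ as }y\to\infty .
\end{equation}
If a link $(T,x)$ contains $v$, then splitting it at the median of $o,v,x$ gives such a pair and one further link. Thus
\begin{equation}\label{eq:H}
Q_r(v\in T)\le H(v),\qquad Q_r(v\in T,\ v\notin[T]_R)\le H_R(v).
\end{equation}

For $k\in\{2,3\}$ and $R\ge1$, let $I_k^R$ be $I_k$ evaluated on the balls $[T_i]_R$. Then $I_k^R\downarrow I_k$. The two functions differ only if two of the trees, one of them translated by some $s\in S$ when $k=2$, share a vertex $v$ that lies outside the $R$-ball of one of them. Split these two links as above. This leaves $k$ unconstrained links, and four links whose total weight, summed over $v$, is at most $\|H_R\|_2\|H\|_2$. Recording the number of edges in these four links, we obtain sequences $\beta_R\ge0$ with
\begin{equation}\label{eq:far}
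\sum_{|\bn|=n}a_\bn P_\bn(I_k^R-I_k)\le(\beta_R*a^{*k})_n,\qquad\sum_m\beta_R(m)\le C\|H_R\|_2 .
\end{equation}

\subsection{The infinite tree}

\begin{lemma}\label{le:nu}
The following statements hold.
\begin{enumerate}
\item[a)] As $r\uparrow1$, the measure $Q_r$ converges weakly to a measure $\nu$ on one-ended trees. The limit satisfies \eqref{eq:mtp} and \eqref{eq:H}. For each grafting map $\phi=\phi_{U,u,s}$ and each measurable subset $B$ of its domain,
\begin{equation}\label{eq:graft}
\nu(\phi(B))=z\,w(U)\,\nu(B).
\end{equation}
\item[b)] If $f$ is local and $F$ is coarse, then $|P_n(fF)-\nu(f)P_n(F)|$ is negligible.
\item[c)] The constants $\kappa_k=\nu^{\otimes k}(I_k)$, $k\in\{2,3\}$, are positive.
\end{enumerate}
\end{lemma}

The tree $\mT_\infty$ is a sample from $\nu$. Note that $I_k^R$ is a finite linear combination of products of local functions. So by b), for coarse $F_1,\ldots,F_k$ and each $R$ there is a negligible sequence $(\epsilon_n)$ with
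\begin{equation}\label{eq:near}
\Big|P_\bn\Big(I_k^R\prod_iF_i(T_i)\Big)-\nu^{\otimes k}(I_k^R)\prod_iP_{n_i}(F_i)\Big|\le\epsilon_{n_1}+\dots+\epsilon_{n_k}.
\end{equation}

\subsection{Enumerative properties}

\begin{proposition}\label{pro:enum}
We have $\chi(r)\sim(2\kappa_3(1-r))^{-1/2}$ as $r\uparrow1$. Moreover, $a_n=O(n^{-1/2})$ and $\kappa_3a_n^{*3}\sim(2\pi\kappa_3)^{-1/2}\sqrt n$.
\end{proposition}

In particular $(a*a)_n=O(1)$, and every negligible sequence satisfies
\begin{equation}\label{eq:negl}
\sum_{m\le n}a_m\epsilon_m\le e\sum_ma_m\epsilon_me^{-m/n}=o(\sqrt n).
\end{equation}

\subsection{Approximation arguments}

The first lemma says that the avoidance constraint does not affect coarse features of the parts.

\begin{lemma}\label{le:split}
For $k\in\{2,3\}$ and coarse functions $F_1,\ldots,F_k$,
\[
\sum_{|\bn|=n}a_\bn\Big|P_\bn\Big(I_k\prod_iF_i(T_i)\Big)-\kappa_k\prod_iP_{n_i}(F_i)\Big|=o(n^{k/2-1}).
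\]
\end{lemma}

The second lemma excludes long thin branches. For an edge $e$ of a finite rooted tree, let $N(e)$ be the number of vertices that $e$ separates from $o$. Let $L_k$ be the largest number of edges with $k\le N(e)<2k$ on a path starting at $o$.

\begin{lemma}\label{le:thin}
There are $C,c>0$ such that $P_n(L_k\ge x)\le C\,(n/k)\exp(-cx^2/k)$ for all $1\le k\le n$ and $x\ge0$.
\end{lemma}

The proof of Lemma~\ref{le:thin} uses Theorem~\ref{te:count}, which does not depend on it.

\subsection{Proof of the main results: Theorems \ref{te:main}, \ref{te:loc} and \ref{te:count}}

\begin{proof}[Proof of Theorem~\ref{te:count}]
Positivity is Lemma~\ref{le:nu}c). We have $(q*a*a)_n=O(1)$. So \eqref{eq:tripod} and Lemma~\ref{le:split} with $F_i=1$ give $(n+1)a_n=\kappa_3a_n^{*3}+o(\sqrt n)$. By Proposition~\ref{pro:enum},
\begin{equation}\label{eq:an}
a_n\sim(2\pi\kappa_3n)^{-1/2},
\end{equation}
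which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:loc}]
Let $f$ be local, and let $Y(T)$ be the absolute value of $\sum_{v\in T}(f(v^{-1}T)-\nu(f))$. The sign $F$ of this sum does not depend on the root, so it is coarse. By \eqref{eq:avg} we have $P_m(Y)/(m+1)=P_m((f-\nu(f))F)$, and this sequence is negligible by Lemma~\ref{le:nu}b).

In a tripod decomposition, $Y(T)\le Y(T_1)+Y(T_2)+Y(T_3)+C$, with $C$ depending only on $f$ and $S$. Hence, by \eqref{eq:negl},
\[
(n+1)a_nP_n(Y)\le3\sum_{m\le n}a_mP_m(Y)(a*a)_{n-m}+C(n+1)a_n=o(n^{3/2}).
\]
Together with \eqref{eq:an} this shows $P_n(Y)=o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:main}]
We verify the assumptions of Lemma~\ref{le:crit}. By \eqref{eq:mtp} we may take $x_1=o$.

\emph{Two points.} Let $b^{(p)}_n$ be the total weight of links $(T,x)$ with $n$ edges in which $p$ edges on the path from $o$ to $x$ are marked. Thus $b^{(0)}=a$ and $b_n^{(p)}=a_n\mathbb E\binom{d_{\mT_n}(x_1,x_2)}{p}$. Cutting the first marked edge and reversing the first of the two resulting links gives
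\[
b_n^{(p)}=\sum_{|\bn|=n-1}a_\bn P_\bn\bigg(I_2(T_1,T_2)\,\frac1{|T_2|}\sum_{x\in T_2}\binom{d_{T_2}(o,x)}{p-1}\bigg).
\]
Since $I_2\le\Delta$, induction yields $b_n^{(p)}=O(n^{(p-1)/2})$. So every moment of $n^{-1/2}d_{\mT_n}(x_1,x_2)$ is bounded. For fixed $K$, we may therefore replace the binomial coefficient by
\[
\frac{|T_2|^{(p-1)/2}}{(p-1)!}\,\min\big(K,\ |T_2|^{-1/2}d_{T_2}(o,x)\big)^{p-1},
\]
at the cost of an error $(O(1/K)+o(1))n^{(p-1)/2}$. The average over $x$ of the last factor is a coarse function of $T_2$. Applying Lemma~\ref{le:split} and then letting $K\to\infty$, we get
\[
b_n^{(p)}=\kappa_2(a*b^{(p-1)})_{n-1}+o(n^{(p-1)/2}).
\]
By \eqref{eq:an} and induction,
\[
b_n^{(p)}\sim\kappa_2^p(2\kappa_3)^{-(p+1)/2}\,n^{(p-1)/2}\big/\Gamma\big(\tfrac{p+1}2\big).
\]
The duplication formula turns this into
\[
\mathbb E[d_{\mT_n}(x_1,x_2)^p]\sim(\kappa_2^2n/\kappa_3)^{p/2}\,2^{p/2}\,\Gamma(1+p/2).
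\]
By Proposition~\ref{pro:crt}i) and the method of moments, \eqref{eq:fdd} holds for $m=2$ with $c_S=\sqrt{\kappa_3}/(2\kappa_2)$.

\emph{More points.} Let $m\ge3$ and assume \eqref{eq:fdd} for $m-1$ points. Let $(T_i,x_i)_{i\le3}$ be the tripod decomposition of $\mT_n$ with respect to $x_1,x_2,x_3$. By \eqref{eq:tripod}, its law is within total variation distance $O(n^{-1/2})$ of the law proportional to $I_3\prod_iw(T_i)$ on triples of links with $n$ edges in total.

Choose $m-3$ further independent uniform vertices in each $T_i$. Let $M_i$ be the matrix of distances between these vertices, $o$ and $x_i$, multiplied by $c_S|T_i|^{-1/2}$. Let $h_i$ be a bounded Lipschitz function. The average $F_i(T_i)$ of $h_i(M_i)$ over $x_i$ and the further vertices is coarse. By the induction hypothesis, $P_n(F_i)$ converges to the corresponding expectation for $m-1$ points of the CRT.

Lemma~\ref{le:split} and \eqref{eq:an} now show that $(|T_i|/n)_{i\le3}$, $M_1$, $M_2$ and $M_3$ converge jointly to independent limits. The first limit is Dirichlet$(\frac12,\frac12,\frac12)$, and the others are distance matrices of $m-1$ points of the CRT. Except on an event of probability $O(1/n)$, each of $x_4,\ldots,x_m$ may be obtained by choosing a part with probability proportional to its size and taking the next unused further vertex in it. Distances between different parts add up through the median. By Proposition~\ref{pro:crt}ii), the same procedure applied to the limits produces the distance matrix of $\xi_1,\ldots,\xi_m$. This proves \eqref{eq:fdd}.

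\emph{Thin branches and the diameter.} Let $k$ range over the powers of two with $k\le n$. The height of $\mT_n$ is at most $\sum_kL_k$. By Lemma~\ref{le:thin},
\begin{equation}\label{eq:dyadic}
P_n\big(L_k\ge x(k/n)^{1/4}\big)\le C\,(n/k)\exp\big(-c\,(x^2/n)\sqrt{n/k}\,\big).
\end{equation}
For $x\ge\sqrt n$ the sum of the right-hand side over $k$ is at most $C\exp(-cx^2/n)$, and $\sum_k(k/n)^{1/4}$ is bounded. This gives the tail bound, which is trivial for $x<\sqrt n$.

Now take $x=\sqrt n$ and sum \eqref{eq:dyadic} over $k\le\eps n$ only. With a probability that tends to one as $\eps\to0$, uniformly in $n$, every vertex lies within distance $C\eps^{1/4}\sqrt n$ of a vertex with more than $\eps n$ descendants. The minimal such vertices have disjoint sets of descendants, so there are at most $2/\eps$ of them. For large $m$, with probability close to one, each of these sets contains one of $x_2,\ldots,x_m$. The subtree spanned by $o,x_2,\ldots,x_m$ then contains all vertices with more than $\eps n$ descendants. This proves \eqref{eq:leaf}.
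\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:space}]
Repeat the induction on $m$, adding to $M_i$ the differences of the positions, multiplied by $c'|T_i|^{-1/4}$. The functions $F_i$ remain coarse. Given the CRT, the increments of $W$ on the three subtrees in Proposition~\ref{pro:crt}ii) are independent Brownian motions indexed by these subtrees. So the limit obeys the same recursion.
\end{proof}

\subsection{Proof of Lemma \ref{le:nu}}

\emph{Step 1: Limit points.} Let $\nu$ be any weak limit point of $Q_r$ as $r\uparrow1$. It lives on infinite trees because $\chi(r)\to\infty$. It satisfies \eqref{eq:mtp}, and it satisfies \eqref{eq:H} because the events there are open. For $B$ in the domain of $\phi=\phi_{U,u,s}$ we have
\[
Q_r(\phi(B))=z\,w(U)\,r^{|U|}\,Q_r\big((1+|U|/|T|)\one_B\big).
\]
The domain is the event that $\omega$ avoids a fixed finite set. By \eqref{eq:H} it can be approximated by local events, uniformly in $r$ and also under $\nu$. Passing to the limit gives \eqref{eq:graft} when $B$ is the intersection of the domain with a local event, and hence for all measurable $B$.

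The links $(U,u)$ with $d_U(o,u)=j$ have total weight at most $\Delta^jG(o,o)^{j+1}<\infty$, as one sees by deleting the edges of the path from $o$ to $u$. So $Q_r(d_T(o,x)\le j)\to0$. If $d_T(o,x)>j$, cut the $(j+1)$th edge of the path from $o$ to $x$. The $Q_r$-probability that the part containing $o$ has more than $M$ edges is at most $\Delta$ times the weight of the links $(U,u)$ with $d_U(o,u)=j$ and $\|U\|>M$. This tends to zero as $M\to\infty$. Hence $\nu$-almost every tree has, for every $j$, a finite branch that contains $o$ and is cut off by an edge at distance $j$ from $o$. Such a tree has exactly one end.

\smallskip
\emph{Step 2: Averages.} Let $f$ be local with values in $[0,1]$. For one-ended $\omega$ put
\[
f^*(\omega)=\limsup_{j\to\infty}|U_j|^{-1}\sum_{v\in U_j}f(v^{-1}\omega).
\]
This quantity is unchanged by re-rooting and by grafting. We show that it is $\nu$-almost surely a limit, with $\nu(f^*)=\nu(f)$, by the covering argument of Katznelson and Weiss \cite{KW}.

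Call a branch \emph{good} if it has at most $M$ vertices and the average of $f$ over it is at least $f^*-\eps$. Finite branches are nested or disjoint. So the maximal good branches, together with singletons for the uncovered vertices, define a partition rule. The root is covered with probability tending to one as $M\to\infty$. Thus \eqref{eq:avg} gives $\nu(f)\ge\nu(f^*)-\eps$ for all $\eps>0$. Applying this also to $1-f$ proves the assertion.

\smallskip
\emph{Step 3: Uniqueness.} Let $\nu$ and $\nu'$ be limit points, possibly equal. Let $E$ and $E'$ be events determined by $f^*$, with $\nu(E)>0$ and $\nu'(E')>0$. Put $\mu=\nu'(\,\cdot\mid E')$. We claim that $\mu(E)>0$.

By the invariance of $f^*$, the measure $\mu$ satisfies \eqref{eq:mtp} and \eqref{eq:graft}. Moreover, $\mu(v\in\omega)\le H(v)/\nu'(E')$. Define
\[
Z_r(\omega)=\sum_{j\ge0}r^{\|U_j\|}.
\]
We have $Z_r^2\le2\sum_j(j+1)r^{\|U_j\|}$. A link $(U,u)$ with a marked vertex on the path from $o$ to $u$ splits into two links. So \eqref{eq:graft} yields
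\begin{equation}\label{eq:second}
\mu(Z_r^2)\le2\Delta\sum_{(U,u)}(d_U(o,u)+1)\,w(U)r^{\|U\|}\le2\Delta\,\chi(r)^2 .
\end{equation}

Set $\eps=\nu(E)/4$. Let $(T,x)$ have law $Q_r$, and let $\omega$ be independent with law $\mu$. By reversal, $x^{-1}T$ also has law $Q_r$. By \eqref{eq:open} and \eqref{eq:H} we can thus fix $y\neq o$ such that
\[
\mathbb P(T\cap xy\omega\ne\emptyset)\le\eps\qquad\text{for all } r.
\]
Fix a shortest path $o=\gamma_0,\ldots,\gamma_\ell=y$ in the Cayley graph.

Suppose that $\mu(E)=0$. Then for every $\delta>0$ there is a local event $A$, depending on $[\,\cdot\,]_R$ say, with $\mu(A)\le\delta$ and $\nu(A)\ge3\eps$. Let $r\uparrow1$ along a sequence with $Q_r\to\nu$. For each fixed $v$ we have $Q_r(x=v)\le G(o,v)/\chi(r)\to0$. So eventually, with probability at least $\eps$, the following three events occur together:
\begin{itemize}
\item $T\in A$;
\item $T\cap xy\omega=\emptyset$;
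\item $x$ has distance more than $R+\ell$ from $o$ in the Cayley graph.
\end{itemize}
In this case let $i'$ be the first index with $x\gamma_{i'}\in xy\omega$, and let $i<i'$ be the last earlier index with $x\gamma_i\in T$. Let $U$ be $T$ together with the path $x\gamma_i,\ldots,x\gamma_{i'-1}$, and put $u=x\gamma_{i'-1}$ and $s=\gamma_{i'-1}^{-1}\gamma_{i'}$. Then $\omega$, re-rooted at its vertex $y^{-1}\gamma_{i'}$, lies in the domain of $\phi=\phi_{U,u,s}$. All trees in the image of $\phi$ have the same $R$-ball as $T$, so they belong to $A$.

There are at most $\ell^2$ pairs $(i,i')$. For a fixed pair, the map $(T,x)\mapsto(U,u)$ is injective and adds fewer than $\ell$ edges. For a fixed pair and fixed $(T,x)$, the set of $\omega$ in question has measure at most $\mu(\operatorname{dom}\phi)$, by \eqref{eq:mtp}. Using \eqref{eq:graft} for $\mu$, we obtain
\[
\eps\,\chi(r)\le\ell^2(zr)^{-\ell}\sum_{\phi:\ \operatorname{im}\phi\subset A}z\,w(U)r^{\|U\|}\mu(\operatorname{dom}\phi)\le\ell^2(zr)^{-\ell}\,\mu(\one_AZ_r).
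\]
By the Cauchy--Schwarz inequality and \eqref{eq:second}, it follows that $\eps\le\ell^2z^{-\ell}\sqrt{2\Delta\delta}$. Neither $\eps$ nor $\ell$ depends on $\delta$, so this is a contradiction. The claim is proved.

The claim shows that $E$ and $E'$ cannot be disjoint. Hence $f^*$ is almost surely equal to one and the same constant under $\nu$ and under $\nu'$. By Step 2 this constant is $\nu(f)=\nu'(f)$. So the limit point is unique, and a) follows.

\smallskip
\emph{Step 4: Proof of b).} In a tree with more than $2M$ vertices, the branches with at most $M$ vertices are nested or disjoint. Let $C_M$ be the largest of them that contains $o$. Put $C_M=\{o\}$ if there is none, or if the tree has at most $2M$ vertices. This is a partition rule, and the average $f_M$ of $f$ over $C_M$ is a local function. By Steps 2 and 3, $f_M\to\nu(f)$ holds $\nu$-almost surely as $M\to\infty$.

For fixed $M$, the coarse function $F$ varies by $o(1)$ over $C_M$ as $n\to\infty$. So \eqref{eq:avg} gives
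\[
|P_n(fF)-\nu(f)P_n(F)|\le\|F\|_\infty\,P_n(|f_M-\nu(f)|)+o(1).
\]
The average of the right-hand side with weights $a_nr^n/\chi(r)$ tends to $\|F\|_\infty\,\nu(|f_M-\nu(f)|)$. This is arbitrarily small for large $M$.

\smallskip
\emph{Step 5: Proof of c).} Let $\omega_1,\omega_2,\omega_3$ be independent with law $\nu$. By \eqref{eq:open} and \eqref{eq:H} there are $y_1,y_2,y_3$ such that the trees $y_i\omega_i$ are pairwise disjoint with positive probability. On this event, join them by two finite paths to a tree with three ends. Let $u$ be the median of the ends. Split the tree at $u$ as in the tripod decomposition, with the ends in place of the marked vertices, and translate by $u^{-1}$. This yields one-ended rooted trees $\omega_i'$ with $I_3(\omega_1',\omega_2',\omega_3')=1$.

The trees $u\omega_i'$ and $y_i\omega_i$ differ in finitely many edges. Cutting both at an edge far out on their common ray shows that $\omega_i=\phi_i(\eta_i)$ and $\omega'_i=\phi'_i(\eta_i)$ for some trees $\eta_i$ and grafting maps $\phi_i,\phi_i'$. For a given choice of these six maps, let $B$ be the set of triples $(\eta_i)$ in their domains with $I_3(\phi_1'\eta_1,\phi'_2\eta_2,\phi'_3\eta_3)=1$. There are only countably many choices. So for one of them, the image of $B$ under $(\phi_1,\phi_2,\phi_3)$ has positive measure. By \eqref{eq:graft}, the set $B$ and its image under $(\phi'_1,\phi'_2,\phi'_3)$ have positive measure too. Hence $\kappa_3>0$.

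Finally, if $I_3(\omega_1,\omega_2,\omega_3)=1$, then $\omega_2=\phi_{\{o\},o,s}(\eta)$ for some $s$ and $\eta$ with $\omega_1\cap s\eta=\emptyset$. So \eqref{eq:graft} gives $\kappa_2\ge\kappa_3$. \qed

\subsection{Proof of the enumerative Proposition \ref{pro:enum}}

Write $\kappa=\kappa_3$.

\smallskip
\emph{Step 1: A differential equation.} Combine \eqref{eq:tripod}, \eqref{eq:far} and \eqref{eq:near} with $F_i=1$. Letting first $r\uparrow1$ and then $R\to\infty$, we find
\[
\sum_n\big|na_n-\kappa a_n^{*3}\big|\,r^n=o(\chi(r)^3).
\]
So the function $X(\sigma)=\chi(e^{-\sigma})$ satisfies
\begin{equation}\label{eq:ode}
-X'(t+i\theta)=\kappa X(t+i\theta)^3+o(X(t)^3)\qquad\text{as } t\downarrow0,
\end{equation}
uniformly in $\theta$. For $\theta=0$ this reads $(X^{-2})'=2\kappa+o(1)$. Hence $X(t)\sim(2\kappa t)^{-1/2}$, which is the first claim. It implies $\sum_{m\le n}a_m\le C\sqrt n$ for $n\ge1$.

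\smallskip
\emph{Step 2: Aperiodicity.} Let $f$ be the indicator that $o$ has degree one, and let $h(\omega)=z\,\#\{s\in S:s\notin\omega\}$. Removing a leaf gives
\[
q_{n+1}P_{n+1}(f)=q_nP_n(h).
\]
Similarly, \eqref{eq:graft} with $U=\{o\}$ gives $\nu(f)=\nu(h)$. This number is positive by \eqref{eq:mtp}, since a one-ended tree has leaves.

By \eqref{eq:H}, the function $h$ can be approximated in mean by local functions, uniformly under all $Q_r$ and $\nu$. So Lemma~\ref{le:nu}b) shows that $|P_n(f)-\nu(f)|$ and $|P_n(h)-\nu(h)|$ are both negligible. We have
\[
\nu(f)\,|a_{n+1}-q_{n+1}-a_n|\le a_{n+1}|P_{n+1}(f)-\nu(f)|+a_n|P_n(h)-\nu(h)| .
\]
Therefore $\sum_n|a_{n+1}-a_n|r^n=o(\chi(r))$. It follows that for each $\theta_0>0$,
\begin{equation}\label{eq:aper}
X(t+i\theta)=o(t^{-1/2})\qquad\text{uniformly for }\theta_0\le|\theta|\le\pi .
\end{equation}

\smallskip
\emph{Step 3: A uniform estimate.} Let $a^\circ_n$ be the coefficients of $\chi^\circ(\zeta)=(2\kappa(1-\zeta))^{-1/2}$. We show that
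\begin{equation}\label{eq:unif}
\sup_{|\zeta|=r}|\chi(\zeta)-\chi^\circ(\zeta)|=o\big((1-r)^{-1/2}\big).
\end{equation}
The analytic functions $\sigma\mapsto\sqrt{2\kappa t}\,X(t\sigma)$ on $\operatorname{Re}\sigma>0$ are locally bounded as $t\downarrow0$, and they converge to $\sigma^{-1/2}$ on the positive axis. By Vitali's theorem they converge locally uniformly. This proves \eqref{eq:unif} for $\zeta=e^{-t-i\theta}$ with $|\theta|\le Kt$, for any fixed $K$.

For the other values of $\theta$, put $\psi_\theta(t)=\sqrt{2\kappa t}\,X(t+i\theta)$. Equation \eqref{eq:ode} becomes
\[
-t\,\psi_\theta'(t)=-\tfrac12\psi_\theta(t)+\tfrac12\psi_\theta(t)^3+o(1),
\]
uniformly in $\theta$. Fix $0<\eps\le1/2$. There is $t_\eps>0$ such that $-t\,\frac{d}{dt}|\psi_\theta|^2<0$ whenever $t\le t_\eps$ and $|\psi_\theta(t)|=\eps$. Thus, if $|\psi_\theta(t_0)|\le\eps$ for some $t_0\le t_\eps$, then $|\psi_\theta(t)|\le\eps$ for all $t\le t_0$.

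Take $K=\eps^{-2}$. As $\theta\to0$, the value $|\psi_\theta(|\theta|/K)|$ tends to $|1+iK|^{-1/2}<\eps$. So there is $\theta_0>0$ such that $|\psi_\theta(t)|\le\eps$ whenever $Kt\le|\theta|\le\theta_0$. For $\theta_0\le|\theta|\le\pi$ and small $t$, the same bound holds by \eqref{eq:aper}. Also $\sqrt t\,|\chi^\circ(e^{-t-i\theta})|\le C\eps$ for $Kt\le|\theta|\le\pi$. Since $\eps$ is arbitrary, \eqref{eq:unif} follows.

\smallskip
\emph{Step 4: The coefficients.} Let $M_n=\max_{m\le n}\sqrt{m+1}\,a_m\ge1$. We claim that
\begin{equation}\label{eq:conv}
a_n^{*3}-(a^\circ)_n^{*3}=o(M_n\sqrt n).
\end{equation}
The left-hand side is a sum of three terms $((a-a^\circ)*b*b')_n$ with $b,b'\in\{a,a^\circ\}$. Each of the sequences $a$, $a^\circ$ and $|a-a^\circ|$ is at most $CM_n(m+1)^{-1/2}$ at indices $m\le n$, and its partial sum up to $m$ is at most $C\sqrt{m+1}$.

Fix $0<\delta<1/3$. First consider the summands in which the index of $b$ or of $b'$ is at most $\delta n$. One of the other two indices is then at least $n/3$. For large $n$, these summands contribute at most
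\[
C\sqrt{\delta n}\cdot M_nn^{-1/2}\cdot\sqrt n=CM_n\sqrt{\delta n}.
\]
For the remaining summands, restrict $b$ and $b'$ to the indices in $(\delta n,n]$. The squared $\ell^2$-norm of each restriction is at most its maximum times its sum, and hence at most $CM_n\delta^{-1/2}$. Apply Cauchy's formula on the circle $|\zeta|=e^{-1/n}$, followed by the Cauchy--Schwarz inequality and Parseval's identity. By \eqref{eq:unif}, these summands contribute $o(\sqrt n)\,M_n\delta^{-1/2}$. Letting $\delta\to0$ proves \eqref{eq:conv}.

We have $\kappa(a^\circ)_n^{*3}\sim(2\pi\kappa)^{-1/2}\sqrt n$. So \eqref{eq:tripod} and \eqref{eq:conv} give
\[
\sqrt{n+1}\,a_n\le C+o(M_n).
\]
If $M_n$ were unbounded, this would fail along the indices at which $M_n$ increases. Hence $a_n=O(n^{-1/2})$, and \eqref{eq:conv} gives the asymptotics of $a_n^{*3}$. \qed

\subsection{Proofs of the approximation arguments: Lemmas \ref{le:split} and \ref{le:thin}}

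\begin{proof}[Proof of Lemma~\ref{le:split}]
We have $\max_{m\le n}a_m^{*k}=O(n^{k/2-1})$. By \eqref{eq:far}, replacing $I_k$ by $I_k^R$ and $\kappa_k$ by $\nu^{\otimes k}(I_k^R)$ changes the sum by at most $\eta_Rn^{k/2-1}$, where $\eta_R\to0$ as $R\to\infty$. By \eqref{eq:near} it remains to show that every negligible sequence satisfies
\[
\sum_{m\le n}a_m\epsilon_m\,a^{*(k-1)}_{n-m}=o(n^{k/2-1}).
\]
For $k=3$ this follows from \eqref{eq:negl} and $a*a=O(1)$. For $k=2$ fix $0<\delta<1/2$. The terms with $n-m\le\delta n$ contribute $O(\sqrt\delta)$, and the others contribute $(\delta n)^{-1/2}o(\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:thin}]
The function $N(e)$ is strictly decreasing along paths from $o$, so $L_k\le k$. Let $1\le p\le k$. The number $\binom{L_k}{p}$ is at most the number of sets of $p$ edges with $k\le N(e)<2k$ that lie on a common path from $o$. Cutting such a set of edges leaves
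\begin{itemize}
\item a link containing $o$, whose number of edges lies in $(n-2k,n]$;
\item $p-1$ further links with at most $k$ edges in total;
\item a rooted tree with at least $k$ vertices, whose size is determined by the other sizes.
\end{itemize}
Each cut edge contributes a factor of at most $\Delta$. Consequently,
\[
q_nP_n\bigg(\binom{L_k}p\bigg)\le\Delta^p\cdot\sum_{n-2k<m\le n}a_m\cdot\sum_{j\le k}a_j^{*(p-1)}\cdot\max_{i\ge k-1}q_i .
\]
The first sum is at most $Ck/\sqrt n$. The second is at most $e^p\chi(e^{-p/k})^{p-1}\le e^p(C\sqrt{k/p})^{p-1}$. The maximum is at most $Ck^{-3/2}$. Since $q_n\ge cn^{-3/2}$ by Theorem~\ref{te:count}, there is $C_0\ge1$ with
\[
P_n\bigg(\binom{L_k}p\bigg)\le\frac nk\Big(C_0\sqrt{k/p}\Big)^p .
\]
For $p\le x\le k$, the inequality $\binom Lp\ge(L/p)^p$ now gives
\[
P_n(L_k\ge x)\le\frac nk\Big(C_0\sqrt{kp}/x\Big)^p.
\]
Choose $p=\lfloor x^2/(e^2C_0^2k)\rfloor\le x$. The bound is then at most $(n/k)e^{-p}$, and it holds trivially if $p=0$.
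\end{proof}

\subsection{Proof of Proposition \ref{pro:ex}iii)}\label{sec:ex}

Let $P$ be the transition operator of simple random walk, with norm $\varrho\le10^{-3}$ on $\ell^2(\Lambda)$. For $0\le t<z$ define $G_t$ as $G$, but with weights $t^{\|T\|}$. Put $g=G_t(o,o)$, $\alpha=t\Delta g$ and $\chi_t=\sum_xG_t(o,x)<\infty$.

Deleting the edges at $o$ shows that $g\le(1+tg)^\Delta\le e^\alpha$. Deleting the path between two marked vertices shows that $G_t\le g\sum_{\ell\ge0}(\alpha P)^\ell$ entrywise. Hence the operator norm of $G_t$ is at most $2g\le2e^2$ as long as $\alpha\le2$.

Now join a rooted tree by an edge $\{o,s\}$ to a disjoint link starting at $s$. Distinct choices give distinct links. Bounding the weight of the intersecting pairs as in \eqref{eq:H}, we get for $\alpha\le2$
\[
\chi_t\ge t\Delta\big(g-(PG_t^3)(o,o)\big)\chi_t\ge\alpha\,(1-8\varrho e^4)\,\chi_t .
\]
Since $8\varrho e^4<1/2$, this excludes $\alpha=2$. The function $t\mapsto\alpha$ is continuous and vanishes at $t=0$, so $\alpha<2$ for all $t<z$. By monotone convergence, the sum in \eqref{eq:square} is at most $(2e^2)^4$. \qed

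\begin{thebibliography}{99}\small
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{AG} M. Albenque and C. Goldschmidt. The Brownian continuum random tree as the unique solution to a fixed point equation. \emph{Electron. Commun. Probab.} 20, 2015.
\bibitem{A2} D. Aldous. The continuum random tree II: an overview. In \emph{Stochastic Analysis (Durham, 1990)}, Cambridge Univ. Press, 1991.
\bibitem{A3} D. Aldous. The continuum random tree III. \emph{Ann. Probab.} 21, 1993.
\bibitem{Amass} D. Aldous. Tree-based models for random distribution of mass. \emph{J. Stat. Phys.} 73, 1993.
\bibitem{Aself} D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. \emph{Ann. Probab.} 22, 1994.
\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.
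\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. Preprint.
\bibitem{BFG} A. Bovier, J. Fr\"ohlich and U. Glaus. Branched polymers and dimensional reduction. In \emph{Critical Phenomena, Random Systems, Gauge Theories}, North-Holland, 1986.
\bibitem{BLP} J. Bricmont, J. L. Lebowitz and C.-E. Pfister. On the equivalence of boundary conditions. \emph{J. Stat. Phys.} 21, 1979.
\bibitem{CFHP1} M. Cabezas, A. Fribergh, M. Holmes and E. Perkins. Historical lattice trees. \emph{Comm. Math. Phys.} 401, 2023.
\bibitem{CFHP2} M. Cabezas, A. Fribergh, M. Holmes and E. Perkins. Random skeletons in high-dimensional lattice trees. Preprint, 2025.
\bibitem{DS} E. Derbez and G. Slade. The scaling limit of lattice trees in high dimensions. \emph{Comm. Math. Phys.} 193, 1998.
\bibitem{FH} R. Fitzner and R. van der Hofstad. NoBLE for lattice trees and lattice animals. \emph{J. Stat. Phys.} 185, 2021.
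\bibitem{HM} B. Haas and G. Miermont. Scaling limits of Markov branching trees with applications to Galton--Watson and random unordered trees. \emph{Ann. Probab.} 40, 2012.
\bibitem{HS90} T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. \emph{J. Stat. Phys.} 59, 1990.
\bibitem{HS92} T. Hara and G. Slade. The number and size of branched polymers in high dimensions. \emph{J. Stat. Phys.} 67, 1992.
\bibitem{Ho} M. Holmes. Convergence of lattice trees to super-Brownian motion above the critical dimension. \emph{Electron. J. Probab.} 13, 2008.
\bibitem{HP} M. Holmes and E. Perkins. On the range of lattice models in high dimensions. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{KW} Y. Katznelson and B. Weiss. A simple proof of some ergodic theorems. \emph{Israel J. Math.} 42, 1982.
\bibitem{MW} N. Madras and C. C. Wu. Trees, animals, and percolation on hyperbolic lattices. \emph{Electron. J. Probab.} 15, 2010.
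\bibitem{MM} J.-F. Marckert and G. Miermont. The CRT is the scaling limit of unordered binary trees. \emph{Random Structures Algorithms} 38, 2011.
\bibitem{Mi} G. Miermont. Tessellations of random maps of arbitrary genus. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem{St} B. Stufler. The continuum random tree is the scaling limit of unlabelled unrooted trees. arXiv:1412.6333.
\bibitem{TH} H. Tasaki and T. Hara. Critical behavior in a system of branched polymers. \emph{Prog. Theor. Phys. Suppl.} 92, 1987.
\bibitem{Th} A. Thom. A remark about the spectral radius. \emph{Int. Math. Res. Not.}, 2015.
\end{thebibliography}

\end{document}
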